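\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title{Einstein metrics on sphere bundles over four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53C25}
\keywords{Einstein metric, sphere bundle, Hitchin-Thorpe inequality, Kerr-NUT-de Sitter metric, desingularization}

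\begin{abstract}
Let $X$ be a closed simply connected $4$-manifold with indefinite intersection form, which is non-spin or has signature zero. We show that $X\times S^{2m+1}$ carries a positive Einstein metric for every $m\ge1$, even when $X$ violates the Hitchin-Thorpe inequality. If $b^+\ne b^-$ and $b^+b^-\ge5$, we show that these products, and the total spaces of all principal $SU(2)$-bundles over $X$, carry infinitely many Einstein metrics. The metrics are obtained by gluing Gibbons-Hawking spaces into Kerr-NUT-de Sitter metrics. The obstruction to the gluing is cancelled by the curvature of a circle bundle.
\end{abstract}

\maketitle

\section{Introduction}\label{intr}

A Riemannian metric $g$ is \textit{Einstein} if
\begin{equation}\label{ee}
\Ric(g)=\lambda g
\end{equation}
for a constant $\lambda$. In dimension $4$ there are topological obstructions to solving \eqref{ee}. The best known one is the Hitchin-Thorpe inequality $2\chi\ge3|\tau|$ between the Euler characteristic and the signature \cite{Hit74}. In higher dimensions no obstruction is known, and Besse asked whether there is any \cite[0.21]{Bes87}. A natural test is to take a $4$-manifold $X$ with no Einstein metric and to multiply it by a sphere. The product retains the intersection form of $X$, and no product metric on it can be Einstein.

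The classical constructions on fiber bundles do not reach such manifolds, because they start from an Einstein base. Wang and Ziller \cite{WanZil90} treated torus bundles over products of Fano K\"ahler-Einstein manifolds. Chen \cite{Che11} treated $3$-sphere bundles over one such manifold, extending the work of Hashimoto, Sakaguchi and Yasui \cite{HasSakYas05} over $\CP^1$. In dimension $4$ these bases are del Pezzo surfaces. Many more positive Einstein $4$-manifolds have been found recently \cite{LiSun26, Ozu26, BroLaf26, ChuSte26}. In particular, Li and Sun \cite[Theorem 1.2]{LiSun26} proved that a closed simply connected $4$-manifold with an effective $2$-torus action has an Einstein metric invariant under some such action iff $\chi\ge3|\tau|$.

Our first result shows that, for odd indefinite forms, every restriction on $\chi$ and $\tau$ disappears after multiplication by $S^3$.

\begin{theorem}\label{prod}
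Let $X$ be a closed simply connected smooth $4$-manifold with indefinite intersection form. If $X$ is spin, assume that its signature is zero. Then $X\times S^{2m+1}$ admits a positive Einstein metric for every $m\ge1$.
\end{theorem}

\begin{example}
For $j\ge9$, the manifold $\CP^2\sharp j\overline{\CP}{}^2$ has no Einstein metric \cite{Hit74}, but its product with $S^3$ has one.
\end{example}

Apart from cases which follow from known $4$-dimensional results, Theorem \ref{prod} is contained in our second result. We denote by $b^\pm$ the dimensions of the maximal definite subspaces of $H^2(X;\R)$.

\begin{theorem}\label{main}
Let $X$ be a closed simply connected smooth non-spin $4$-manifold with $b^+\ne b^-$ and $b^+b^-\ge5$. Let $M$ be either $X\times S^{2m+1}$, $m\ge1$, or the total space of an arbitrary principal $SU(2)$-bundle over $X$. Then $M$ carries a sequence of metrics $g_j$ with $\Ric(g_j)=4g_j$ and volumes tending to zero. In particular, the moduli space of Einstein structures on $M$ has infinitely many components.
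\end{theorem}

\begin{remark}
Chen \cite[\S1]{Che11} raised the problem of counting the components of this moduli space for his $3$-sphere bundles over Fano manifolds. Theorem \ref{main} solves the corresponding problem for the $3$-sphere bundles considered here.
\end{remark}

\begin{remark}
We do not settle Besse's question. Even for products $X\times S^3$, our method says nothing about definite intersection forms, or about spin manifolds with nonzero signature.
\end{remark}

The proof has three ingredients. The first is topological. If $L$ is a complex line bundle over $X$, then the sphere bundle of $L\oplus L$ depends only on $c_1(L)^2$. So $c_1(L)$ can go to infinity in an isotropic direction while the total space stays fixed. Wang and Ziller \cite{WanZil90} used the same freedom to find infinitely many Einstein metrics on $S^2\times S^{2m+1}$. In the limit, \eqref{ee} becomes the Einstein equation on a circle bundle over $X$ with isotropic curvature class.

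The second ingredient is an explicit solution of this limiting equation over an orbifold $X_0$ resolved by $X$. It belongs to the Kerr-NUT-de Sitter family \cite{CheLuPop06, CveLuPagPop09}. We prove that the members of this family which we use are nondegenerate among invariant metrics.

The third ingredient is a desingularization. Biquard \cite{Biq13, Biq16} discovered that gluing an ALE space into an Einstein $4$-orbifold is obstructed by the curvature at the singular point (see also \cite{Ozu22}). We follow his method, and find that on a circle bundle the obstruction acquires a second term. It becomes
\begin{equation}\label{bal}
\kappa\cdot(\text{area of }\Sigma)+A'\cdot(\text{flux through }\Sigma)=0
\end{equation}
for each exceptional sphere $\Sigma$, where $\kappa$ and $A'$ are nonzero constants. A small flux therefore determines the areas, and the gluing goes through. The flux plays the role that a variable cone angle plays in \cite{LiSun26}, but it causes no singularity.

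In \S\ref{top}, we describe $X_0$ and $X$. In \S\ref{kds}, we construct the explicit solution over $X_0$, and in \S\ref{non} we prove its nondegeneracy. The gluing is carried out in \S\ref{glu}. Theorems \ref{prod} and \ref{main} are deduced in \S\ref{pe}.

Throughout, $\Delta=\tr\nabla^2$ on functions, $\Delta_H$ is the Hodge Laplacian, and $\Delta_L$ is the Lichnerowicz Laplacian. Curvature tensors are normalized so that $R(e_1,e_2,e_1,e_2)$ is the sectional curvature.

\section{Toric orbifolds}\label{top}

Fix integers $b>a\ge1$ with $ab\ge5$. Label the sides of a rectangle, in cyclic order, by
\[
v_1=(1,a),\qquad v_2=(1,0),\qquad v_3=(0,1),\qquad v_4=(-b,1-ab).
\]
Let $X_0$ be the orbifold obtained from the product of the rectangle with $T^2=\R^2/2\pi\Z^2$ by collapsing, over each side, the circle generated by its label. Denote by $D_i$ the sphere over the $i$th side, co-oriented by $v_i$, and put $p_i=D_i\cap D_{i+1}$. The determinants $d_i=\det(v_i,v_{i+1})$ are $-a,1,b,-1$. So $p_2$ and $p_4$ are smooth points.

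Near $p_i$ we use a uniformizing chart $\C^2$ in which $v_i$ and $v_{i+1}$ generate the standard rotations of the two factors. The vectors $(v_2-v_1)/a$ and $(v_4-v_3)/b$ are integral. Hence the local groups at $p_1$ and $p_3$ are the cyclic subgroups of $SU(2)$ of orders $a$ and $b$, generated by matrices $\mathrm{diag}(\zeta,\zeta^{-1})$. Let $X$ be the manifold obtained by replacing each singular point $p$ with its minimal resolution $N_p$. This inserts, as new labels, the lattice points of the segments $[v_1,v_2]$ and $[v_3,v_4]$. If $a=1$, the only singular point is $p_3$.

The group $K=T^2\rtimes\Z_2$ acts on $X_0$ and on $X$, where $\Z_2$ changes the signs of the angles. We use the standard description of the topology of such spaces \cite{OrlRay70}. The classes $D_i$ span $H^2(X_0;\R)$, subject to the relations $\sum_il(v_i)D_i=0$ for $l\in(\R^2)^\ast$, and the orientation can be chosen so that $D_i\cdot D_{i+1}=1/d_i$. The same holds for $X$ with its labels.

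\begin{lemma}\label{form}
$X$ is simply connected, and its intersection form is odd with $b^+=a$ and $b^-=b$. There is an orthogonal splitting
\[
H^2(X;\R)=H^2(X_0;\R)\oplus\bigoplus_pH^2(N_p;\R),
\]
and $D_2,D_4$ is an orthogonal basis of the first summand with $D_2^2=1/a$ and $D_4^2=-1/b$.
\end{lemma}

\begin{proof}
The labels generate $\Z^2$, so $X$ is simply connected. The splitting is the Mayer-Vietoris decomposition. The spheres $D_2$ and $D_4$ are disjoint, and their squares follow from the relation $D_1+D_2-bD_4=0$. Since $d_1<0<d_3$, the $a-1$ exceptional spheres over $p_1$ span a positive definite subspace, and the $b-1$ over $p_3$ span a negative definite one. In $X$, the label $(1,0)$ lies between $(1,1)$ and $(0,1)$. So the corresponding sphere has square $1$.
\end{proof}

Put $s=\sqrt{b/a}>1$ and $k=\sqrt{ab}-1>1$. A direct check gives
\begin{equation}\label{rel}
sk\,v_1+s\,v_2+k\,v_3+v_4=0,\qquad(D_2-sD_4)^2=0.
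\end{equation}

\section{Kerr-NUT-de Sitter metrics}\label{kds}

\subsection{Local metrics}

Choose numbers
\begin{equation}\label{par}
0<y_1<y_2<1<x_1<x_2,\qquad(x_1-1)(x_2-1)=(1-y_1)(1-y_2).
\end{equation}
Put $x_0=y_1y_2$, $y_3=x_1x_2$, $c=x_0y_3$, and
\[
U(z)=-(z-x_0)(z-x_1)(z-x_2),\qquad V(z)=(z-y_1)(z-y_2)(z-y_3).
\]
By \eqref{par}, the roots of $U$ and of $V$ have the same sum and the same product. Evaluating at $z=1$, we get
\begin{equation}\label{mu}
U(z)+V(z)=-\mu z,\qquad\mu=(x_1-1)(x_2-1)(y_3-x_0)>0.
\end{equation}
On the rectangle $[x_1,x_2]\times[y_1,y_2]$, let
\[
u=x-y,\qquad q_1=\frac{U(x)}{xu},\qquad q_2=\frac{V(y)}{yu},\qquad q_0=\frac c{xy}.
\]
On the product of the open rectangle with $\R^3$, consider the metric $g_Y=\gamma_1+\gamma_2+\gamma_0$, where
\begin{align*}
\gamma_1&=\frac{u\,dx^2}{4U(x)}+q_1(d\psi_0+y\,d\psi_1)^2,\\
\gamma_2&=\frac{u\,dy^2}{4V(y)}+q_2(d\psi_0+x\,d\psi_1)^2,\\
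\gamma_0&=q_0\bigl(d\psi_0+(x+y)\,d\psi_1+xy\,d\psi_2\bigr)^2.
\end{align*}
This is the $5$-dimensional Kerr-NUT-de Sitter metric of \cite{CheLuPop06}, whose coordinates are $\sqrt x$ and $\sqrt y$. It satisfies $\Ric(g_Y)=4g_Y$. Its volume density is a constant multiple of $u$, and for functions of $x$ and $y$ we have
\begin{equation}\label{lap}
\Delta f=\frac4u\bigl((Uf_x)_x+(Vf_y)_y\bigr).
\end{equation}
The connection and curvature forms in the obvious orthonormal frame are computed in \cite{HamHouOotYas07}. In our notation they give the following.

\begin{lemma}\label{cur}
The plane spanned by a frame vector of $\gamma_i$ and a frame vector of $\gamma_j$, $i\ne j$, has curvature $K_{ij}$, where
\[
K_{12}=1-\frac{\mu(x+y)}{u^3},\qquad K_{10}=1-\frac\mu{u^2},\qquad K_{20}=1+\frac\mu{u^2}.
\]
If $e_1,e_2$ and $e_3,e_4$ are the frames of $\gamma_1$ and $\gamma_2$, then $R(e_1,e_2,e_3,e_4)=\pm4\mu\sqrt{xy}/u^3$. For a tensor $\sigma=\sum\sigma_i(x,y)\gamma_i$, we have
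\begin{align*}
\diver\sigma&=\Bigl(\partial_x\sigma_1+\frac{\sigma_1-\sigma_2}u+\frac{\sigma_1-\sigma_0}{2x}\Bigr)dx+\Bigl(\partial_y\sigma_2+\frac{\sigma_1-\sigma_2}u+\frac{\sigma_2-\sigma_0}{2y}\Bigr)dy,\\
|\nabla\sigma|^2&=2|d\sigma_1|^2+2|d\sigma_2|^2+|d\sigma_0|^2+\mathcal C(\sigma),\\
\mathcal C(\sigma)&=\frac{4(x+y)(q_1+q_2)}{u^2}(\sigma_1-\sigma_2)^2+\frac{2(q_1+2q_0)}x(\sigma_1-\sigma_0)^2+\frac{2(q_2+2q_0)}y(\sigma_2-\sigma_0)^2.
\end{align*}
\end{lemma}

\subsection{Smooth collapse}

For $z\in\R$, let $\tilde\ell_z=z^2\partial_{\psi_0}-z\partial_{\psi_1}+\partial_{\psi_2}$. The three $1$-forms in the $d\psi_j$ which appear in $\gamma_1,\gamma_2,\gamma_0$ take the values
\begin{equation}\label{val}
z(z-y),\qquad z(z-x),\qquad(z-x)(z-y)
\end{equation}
on $\tilde\ell_z$. Define
\[
\ell_{x_i}=\frac{\tilde\ell_{x_i}}{\sqrt{x_i}\,U'(x_i)},\qquad\ell_{y_j}=\frac{\tilde\ell_{y_j}}{\sqrt{y_j}\,V'(y_j)},\qquad i,j=1,2.
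\]

\begin{lemma}\label{smo}
Let $\phi_1,\phi_2,\phi_3$ be the linear coordinates on $\R^3$ dual to a basis which starts with $\ell_{x_i},\ell_{y_j}$. Put $r_1=|x-x_i|^{1/2}$ and $r_2=|y-y_j|^{1/2}$. In the coordinates $(r_1e^{\sqrt{-1}\phi_1},r_2e^{\sqrt{-1}\phi_2},\phi_3)\in\C^2\times\R$, each of $\gamma_1,\gamma_2,\gamma_0$ extends smoothly across $r_1r_2=0$, and $g_Y$ extends as a metric.
\end{lemma}

\begin{proof}
The forms $r_l\,dr_l$ and $r_l^2d\phi_l$ are smooth. By \eqref{val}, $\gamma_0$ is smooth, and $d\psi_0+y\,d\psi_1$ differs from $f\,d\phi_1$ by a smooth form, where $f=\sqrt{x_i}(x_i-y)/U'(x_i)$. Thus, modulo smooth terms,
\[
\gamma_1=\frac{ur_1^2}U\,dr_1^2+\frac{Uf^2}{xur_1^2}\,r_1^2d\phi_1^2.
\]
The two coefficients are smooth functions of $(x,y)$, and both equal $u/|U'(x_i)|$ when $r_1=0$. So $\gamma_1$ is smooth, and the same argument applies to $\gamma_2$. Positivity on $r_1r_2=0$ is clear from these expressions and \eqref{val}.
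\end{proof}

Let $\Pi(z)=(z-x_1)(z-x_2)(z-y_1)(z-y_2)$. The sum of $\tilde\ell_z/\Pi'(z)$ over the roots of $\Pi$ is zero. Evaluating \eqref{mu} at these roots, we can write this as $\sum n_z\ell_z=0$, where
\begin{align*}
n_{x_1}&=\sqrt{x_1}(x_2-1)(x_1-x_0),&n_{y_2}&=\sqrt{y_2}(1-y_1)(y_3-y_2),\\
n_{x_2}&=\sqrt{x_2}(x_1-1)(x_2-x_0),&n_{y_1}&=\sqrt{y_1}(1-y_2)(y_3-y_1).
\end{align*}
Up to scale, it is the only linear relation among the four vectors.

\begin{proposition}\label{exi}
The parameters \eqref{par} can be chosen so that $(n_{x_1},n_{y_2},n_{x_2},n_{y_1})$ is proportional to $(sk,s,k,1)$.
\end{proposition}

\begin{proof}
Allow $x_1=x_2$ and $y_1=y_2$ for the moment. Put $\xi_i=x_i-1$, $\eta_j=1-y_j$, and $\omega=\sqrt{\xi_1\xi_2}=\sqrt{\eta_1\eta_2}<1$. We use as coordinates
\[
P=\xi_2/\xi_1\ge1,\qquad Q=\frac{y_2\eta_1}{y_1\eta_2}\ge1,\qquad y_2\in(0,1).
\]
The function $S(z)=(1+z/\xi_1)/(1+z/\xi_2)$ is nondecreasing for $z>0$, and $S(\omega)=\sqrt P$. Since $1-x_0\ge\eta_1\ge\omega$, we have
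\[
\frac{n_{x_1}}{n_{x_2}}=S(1-x_0)\sqrt{S(1)/P}\ge P^{1/4}.
\]
In the same way, $y_3-1\ge\xi_2\ge\omega$ gives
\[
\frac{n_{y_2}}{n_{y_1}}=\sqrt{\frac{y_2}{y_1}}\cdot\frac{1+(y_3-1)/\eta_2}{1+(y_3-1)/\eta_1}\ge Q^{1/2}.
\]
These two ratios equal $1$ when $P=1$ and when $Q=1$, respectively.

Now restrict to $1\le P\le s^4$ and $1\le Q\le s^2$. As $y_2\to1$, the numbers $\xi_i,\eta_j$ tend to $0$ and remain comparable. Then both $n_{x_1}+n_{x_2}$ and $n_{y_1}+n_{y_2}$ are asymptotic to $2\omega^2+(\xi_1+\xi_2)(\eta_1+\eta_2)$. As $y_2\to0$, we have $\omega\to1$, so the first sum is bounded below, while the second tends to $0$. These limits are uniform in $P$ and $Q$. By the Poincar\'e-Miranda theorem, there is a point where
\[
\frac{n_{x_1}}{n_{x_2}}=\frac{n_{y_2}}{n_{y_1}}=s,\qquad\frac{n_{x_1}+n_{x_2}}{n_{y_1}+n_{y_2}}=k.
\]
At this point $P,Q>1$, because $s>1$.
\end{proof}

\subsection{The solution over $X_0$}\label{orb}

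From now on we fix these parameters. We number the sides $x=x_1$, $y=y_2$, $x=x_2$, $y=y_1$ by $1,2,3,4$, and write $\ell_1,\dots,\ell_4$ for their vectors. By \eqref{rel} and Proposition \ref{exi}, there is a linear map $\pi:\R^3\to\R^2$ with $\pi(\ell_i)=v_i$. Let $\ell_0$ span its kernel. Then $\ell_0,\ell_i,\ell_{i+1}$ is a basis for each $i$. Using it in Lemma \ref{smo}, we see that the quotient by the flow of $\ell_0$ is a uniformizing chart of $X_0$. So locally
\[
g_Y=g_0+e^{2\varphi_0}\theta^2,\qquad\theta(\ell_0)=1,\qquad d\theta=F_0,
\]
where $g_0$, $\varphi_0$ and $F_0$ are a smooth metric, function and closed $2$-form on the orbifold $X_0$. They are preserved by $K$, except that $\Z_2$ changes the sign of $F_0$.

We write $Y$ for this local $5$-dimensional geometry. It need not close up to a manifold, since $s$ and $k$ may be irrational. An \textit{invariant} tensor on $Y$ means a smooth tensor preserved by the translations of $\R^3$ and by $\psi\mapsto-\psi$. Such tensors are sections of bundles over $X_0$. We integrate invariant functions over $X_0$ against $e^{\varphi_0}dv_{g_0}$, which amounts to integrating against $u\,dx\,d y$. The divergence theorem then holds as on a closed manifold.

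\begin{lemma}\label{iso}
$[F_0]$ is a nonzero multiple of $D_2-sD_4$. In particular, $[F_0]^2=0$.
\end{lemma}

\begin{proof}
Since $v_1$ and $v_3$ are independent, there is a covector $l$ on $\R^3$ with $l(\ell_0)=1$ and $l(\ell_1)=l(\ell_3)=0$. The form $\theta-l$ descends to a primitive of $F_0$ on the complement of the $D_i$. Its integral over a small loop around $D_i$ tends to $-2\pi l(\ell_i)$. Hence $[F_0]=\pm2\pi\bigl(l(\ell_2)D_2+l(\ell_4)D_4\bigr)$. Finally, $s\,l(\ell_2)+l(\ell_4)=0$ and $l\ne0$.
\end{proof}

Let $p$ be $p_1$ or $p_3$. Let $e_1,e_2$ and $e_3,e_4$ be oriented orthonormal bases of the two factors of the chart $\C^2$ at $p$. By torus invariance,
\[
F_0(p)=A_p\,\omega_e+B_p\,\bar\omega_e,\qquad\omega_e=e^{12}+e^{34},\qquad\bar\omega_e=e^{12}-e^{34}.
\]
Using the curvature of $g_Y$ over $p$, we define
\begin{equation}\label{kap}
\kappa_p=4-2K_{12}+R(e_1,e_2,e_3,e_4).
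\end{equation}
The numbers $\kappa_p$ and $e^{2\varphi_0(p)}A_p$ will be the coefficients in \eqref{bal}.

\begin{lemma}\label{coe}
$\kappa_p>0$ and $A_p\ne0$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be the corner corresponding to $p$. By Lemma \ref{cur},
\[
\kappa_p=2+2\mu(\sqrt x\pm\sqrt y)^2/u^3>0.
\]

For $\xi\in\R^3$, let $w_1(\xi)=\frac12d\xi^\flat(e_1,e_2)$ and $w_2(\xi)=\frac12d\xi^\flat(e_3,e_4)$. Then $w_1(\xi)$ is the limit at the corner of $g_Y(\xi,\ell_x)/g_Y(\ell_x,\ell_x)$, and similarly for $w_2$ and $\ell_y$. The covector $w_1+w_2$ takes the value $1$ on $\ell_x$ and $\ell_y$, and the value $e^{2\varphi_0(p)}A_p$ on $\ell_0$.

Suppose that $A_p=0$. Then $w_1+w_2=l\circ\pi$, where $l=(1,0)$ if $p=p_1$, and $l=(-a,1)$ if $p=p_3$. In the first case $l(v_3)=0$, and in the second case $l(v_1)=0$. Write $\{x,x'\}=\{x_1,x_2\}$ and $\{y,y'\}=\{y_1,y_2\}$. In both cases we conclude that $w_1+w_2$ vanishes on $\tilde\ell_{x'}$.

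At the corner, $U'=(x-x_0)(x'-x)$, $V'=(y'-y)(y_3-y)$ and $q_0=x'y'$. Put $C=x'(x'-x)(1-y')/u\ne0$. Then \eqref{val} and \eqref{par} give
\begin{align*}
w_1(\tilde\ell_{x'})&=\frac{(x'-y)\bigl(x'U'-q_0(x'-x)u\bigr)}{u\sqrt x}=C\sqrt x\,(x'-y),\\
w_2(\tilde\ell_{x'})&=\frac{(x'-x)\bigl(q_0(x'-y)u-x'V'\bigr)}{u\sqrt y}=C\sqrt y\,(x+x'-2y).
\end{align*}
These numbers have the same sign, which is a contradiction.
\end{proof}

\section{Nondegeneracy}\label{non}

In this section we prove the following proposition.

\begin{proposition}\label{nd}
On $Y$, the operators $-\Delta-8$, $\Delta_H-8$ and $\Delta_L-8$ are injective on invariant functions, $1$-forms and symmetric $2$-tensors, respectively.
\end{proposition}

The main case is that of transverse traceless (TT) tensors. We write $\mathcal L=\Delta_L-8=\nabla^\ast\nabla-2\mathring R$. We will exhibit one negative direction of $\mathcal L$, and show that there is no room for another nonpositive one.

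\subsection{The first eigenvalue}

\begin{lemma}\label{eig}
The first nonzero eigenvalue of $-\Delta$ on invariant functions is greater than $8$.
\end{lemma}

\begin{proof}
We start with a one-dimensional estimate.

\begin{claim}\label{leg}
Let $S=1+\epsilon\xi$ with $|\epsilon|<1$. The first nonzero eigenvalue of the problem $-((1-\xi^2)Sf')'=\nu Sf$ on $[-1,1]$ satisfies $\nu\ge2$.
\end{claim}

Indeed, the eigenfunction $f$ changes sign exactly once. So we may assume that $h=(1-\xi^2)Sf'$ is positive on $(-1,1)$. Let $h_0=(1-\xi^2)(1+\epsilon\xi/2)$. Then
\[
-\Bigl(\frac{h'}S\Bigr)'=\frac{\nu h}{(1-\xi^2)S},\qquad-\Bigl(\frac{h_0'}S\Bigr)'=\frac{2h_0}{(1-\xi^2)S}+\frac{\epsilon^2(1+\xi^2)}{2S^2}.
\]
Both $h$ and $h_0$ vanish at $\pm1$. The claim follows by integrating the first equation against $h_0$ and the second against $h$.

By \eqref{lap} and the min-max principle, it suffices to show that the quadratic form
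\[
\iint\bigl(Uf_x^2-2xf^2\bigr)+\bigl(Vf_y^2+2yf^2\bigr)\,dx\,dy
\]
has at most one nonpositive eigenvalue on $L^2(dx\,dy)$. Its eigenvalues are $E_i+E_j'$, where $E_0<E_1<\cdots$ and $E_0'<E_1'<\cdots$ are the eigenvalues of the two one-dimensional forms. Clearly $E_0\ge-2x_2$ and $E_0'\ge2y_1$. Apply Claim \ref{leg}, after an affine change of variable, with $S$ proportional to $x-x_0$ and to $y_3-y$. This gives $E_1\ge-2x_0$ and $E_1'\ge2y_3$. Hence
\[
E_1+E_0'\ge2(y_1-x_0)>0,\qquad E_0+E_1'\ge2(y_3-x_2)>0.\qedhere
\]
\end{proof}

\subsection{A negative direction}

The next tensor is an analogue of the destabilizing tensors built from harmonic forms in dimension $4$ (cf. \cite{BiqOzu23}). Put $\beta=x^{-1/2}u^{-2}$ and $w=u/x\in(0,1)$, and let $\sigma=\sum\sigma_i\gamma_i$ with
\[
\sigma_1=-\beta(1+w/2),\qquad\sigma_2=\beta,\qquad\sigma_0=\beta w.
\]

\begin{lemma}\label{neg}
$\sigma$ is an invariant TT tensor, and $\int\langle\mathcal L\sigma,\sigma\rangle<0$.
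\end{lemma}

\begin{proof}
The tensor is smooth by Lemma \ref{smo}. It is traceless, and it is divergence-free by Lemma \ref{cur}. We have $|\sigma|^2=\beta^2n$, where $n=4+2w+\frac32w^2$. Let $\sum'$ denote summation over $i=1,2,0$ with multiplicities $2,2,1$. By Lemma \ref{cur},
\[
\langle\mathcal L\sigma,\sigma\rangle=-{\sum}'\sigma_i\Delta\sigma_i+\mathcal C(\sigma)-2\langle\mathring R\sigma,\sigma\rangle,
\]
where
\[
-2\langle\mathring R\sigma,\sigma\rangle=-8|\sigma|^2+8K_{12}(\sigma_1-\sigma_2)^2+4K_{10}(\sigma_1-\sigma_0)^2+4K_{20}(\sigma_2-\sigma_0)^2.
\]
To compute the first term we use \eqref{lap} and
\begin{align*}
{\sum}'\sigma_i\partial_x\sigma_i&=-\tfrac{\beta^2}u\bigl(8+5w+\tfrac72w^2+\tfrac94w^3\bigr),\\
{\sum}'\sigma_i\partial_y\sigma_i&=\tfrac{\beta^2}u\bigl(8+3w+\tfrac32w^2\bigr),\\
{\sum}'\sigma_i\partial_x^2\sigma_i&=\tfrac{\beta^2}{u^2}\bigl(24+16w+11w^2+9w^3+\tfrac{45}8w^4\bigr),\\
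{\sum}'\sigma_i\partial_y^2\sigma_i&=\tfrac{\beta^2}{u^2}\bigl(24+8w+3w^2\bigr).
\end{align*}
By \eqref{mu}, the sum of the roots of $U$ equals $q_1+q_2+q_0+x+y+\mu/u$. Therefore
\begin{align*}
U'(x)&=(u+x)q_1+xq_2+uq_0-xu+\mu x/u,\\
V'(y)&=-yq_1+(u-y)q_2+uq_0-yu-\mu y/u.
\end{align*}
We substitute these expressions, together with $x=u/w$ and $y=u(1-w)/w$. Each of the three terms, divided by $\beta^2$, is then a linear combination of the quantities in the first column of the following table, with the coefficients shown.
\[
\renewcommand{\arraystretch}{1.4}
\small
\begin{array}{c|c|c|c}
&-\sum'\sigma_i\Delta\sigma_i&\mathcal C(\sigma)&-2\langle\mathring R\sigma,\sigma\rangle\\\hline
1&-10n&0&2n\\
\mu/(u^2w)&64+8w^2+3w^3&0&-64-8w^2-3w^3\\
q_1/(uw)&-32-32w-16w^2-19w^3-\frac{27}2w^4&32-4w^2+5w^3+\frac92w^4&0\\
q_2/(uw)&-32+32w+16w^2+9w^3&32-4w^2-3w^3&0\\
q_0w/u&8+8w+9w^2&8+8w+9w^2&0
\end{array}
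\]
The terms with $\mu$ cancel. The terms with $q_1$ and $q_2$ add up to $4q_1\sum'\sigma_i\partial_x\sigma_i+4q_2\sum'\sigma_i\partial_y\sigma_i$. Thus
\[
\langle\mathcal L\sigma,\sigma\rangle=-8|\sigma|^2+\tfrac12\bigl\langle\nabla|\sigma|^2,\nabla\log(xy)\bigr\rangle+\frac{\beta^2q_0w}u\bigl(16+16w+18w^2\bigr).
\]
By \eqref{lap} and \eqref{mu},
\[
\Delta\log(xy)=-8+\frac{4q_0w(2-w)}{u(1-w)}.
\]
Integration by parts now yields
\[
\int\langle\mathcal L\sigma,\sigma\rangle=-\int\Bigl(4|\sigma|^2+\frac{15\beta^2q_0w^4}{u(1-w)}\Bigr)<0.\qedhere
\]
\end{proof}

\subsection{The remaining directions}

Over the open rectangle, write $g_Y=\check g+B_{jl}\,d\psi_jd\psi_l$. In the coordinates defined by $d\xi=dx/(2\sqrt U)$ and $d\eta=dy/(2\sqrt V)$, we have $\check g=u(d\xi^2+d\eta^2)$. By reflecting the rectangle in its sides we obtain a torus $\mathbb T$ made of four copies of it. Near a side, $\xi$ or $\eta$ (measured from that side) is an odd smooth function of $r_1$ or $r_2$.

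An invariant symmetric $2$-tensor is block diagonal with respect to the above splitting. By Lemma \ref{smo}, its first block extends to a smooth tensor on $\mathbb T$ which is preserved by the reflections. Conversely, smooth functions and vector fields on $\mathbb T$ which are preserved by the reflections define invariant ones on $Y$, since an even smooth function of $r$ is a smooth function of $r^2$.

The next lemma rests on the convexity of the harmonic map energy in the torus directions, which is familiar from black hole uniqueness theorems \cite{Maz82}. For a variational treatment of compact toric Einstein $4$-manifolds, see \cite{ChuSte26}.

\begin{lemma}\label{pos}
Let $h\ne0$ be an invariant TT tensor such that
\begin{equation}\label{mod}
\int_{\mathbb T}\frac{h_{\xi\xi}-h_{\eta\eta}}u\,d\xi\,d\eta=0.
\end{equation}
Then $\int\langle\mathcal Lh,h\rangle>0$.
\end{lemma}

\begin{proof}
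Consider on $\mathbb T$ the equation
\[
(\partial_\xi+\sqrt{-1}\,\partial_\eta)(W^\xi+\sqrt{-1}\,W^\eta)=-\frac1u\Bigl(\frac{h_{\xi\xi}-h_{\eta\eta}}2+\sqrt{-1}\,h_{\xi\eta}\Bigr).
\]
The right-hand side has mean zero, by \eqref{mod} and because $h_{\xi\eta}$ is odd. So there is a solution $W$, which we average over the reflections. The first block of $h+L_Wg_Y$ is then a multiple of $\check g$. Hence
\[
h+L_Wg_Y=h'+2fg_Y,\qquad h'=2\nu\check g+(B\Xi)_{jl}\,d\psi_jd\psi_l,\qquad\tr\Xi=0,
\]
where $f$, $\nu$ and $h'$ are smooth on $Y$. Integrating the trace gives $\int(4\nu+10f)=0$.

Let $\mathcal H$ be the Hessian of the functional $\int(\scal-12)\,dv$ at its critical point $g_Y$. It annihilates Lie derivatives, and TT tensors are $\mathcal H$-orthogonal to conformal variations. Moreover (cf. \cite[4.60]{Bes87}),
\[
\mathcal H(h)=-\frac12\int\langle\mathcal Lh,h\rangle,\qquad\mathcal H(2fg_Y)=\int\bigl(24|df|^2-120f^2\bigr).
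\]

We compute $\mathcal H(h')$ along the path of smooth metrics $g_Y\exp(\epsilon g_Y^{-1}h')$, whose blocks are $e^{2\epsilon\nu}\check g$ and $Be^{\epsilon\Xi}$. Put $\varrho=\sqrt{\det B}$ and $J=B^{-1}dB$. The scalar curvature of such a block metric is
\[
\scal(\check g)-2\varrho^{-1}\check\Delta\varrho+\varrho^{-2}|d\varrho|^2-\tfrac14\check g^{ij}\tr(J_iJ_j).
\]
Along the path $\varrho$ is constant. So the first three terms, multiplied by the volume form, are affine in $\epsilon$. Furthermore, $\dot J=d\Xi+[J,\Xi]$, which is the $B$-adjoint of $d\Xi$ because $B\Xi$ is symmetric, and $\ddot J=[\dot J,\Xi]$. Thus the second derivative of $\tr(J_iJ_i)$ is $2\tr(\dot J_i\,\partial_i\Xi)=2|\partial_i\Xi|^2$. It follows that
\[
\mathcal H(h')=-\int\bigl(\tfrac12|d\Xi|^2+48\nu^2\bigr).
\]

Since $\mathcal H(h')=\mathcal H(h)+\mathcal H(2fg_Y)$, we obtain
\[
\frac12\int\langle\mathcal Lh,h\rangle=\int\bigl(24|df|^2-120f^2+\tfrac12|d\Xi|^2+48\nu^2\bigr).
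\]
Let $\bar f$ be the mean of $f$. Then $\int\bar f^2\le\frac4{25}\int\nu^2$. By Lemma \ref{eig}, the right-hand side is at least
\[
\int\bigl(72(f-\bar f)^2+\tfrac12|d\Xi|^2+28\nu^2\bigr).
\]

Suppose that this vanishes. Then $\nu=f=0$ and $\Xi$ is a constant matrix. On the axis of $\ell_i$, the tensor $h'$ is invariant under the rotations of the normal plane, and it annihilates the radial direction. So it annihilates that plane, and $|\Xi\ell_i|/|\ell_i|\to0$ at the axis. The Killing field $\Xi\ell_i$ therefore vanishes there together with its derivative, and hence is zero. The $\ell_i$ span $\R^3$, so $\Xi=0$. Then $h=-L_Wg_Y$, and since $h$ is divergence-free, $h=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nd}]
For functions this is Lemma \ref{eig}. Let $W$ be an invariant $1$-form with $\Delta_HW=8W$. Its divergence lies in the kernel of $-\Delta-8$, and so vanishes. By Bochner's formula, $W$ is dual to a Killing field. Being invariant, this field is tangent to the rectangle. On $\mathbb T$ it is conformal, hence constant, and hence zero by the reflection symmetries.

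Now let $h$ be invariant with $\mathcal Lh=0$. By the previous two cases its trace and divergence vanish. If $h\ne0$, then by Lemma \ref{neg} the tensors $h$ and $\sigma$ span a plane on which $\mathcal L$ is nonpositive. This plane contains a nonzero tensor satisfying \eqref{mod}, contrary to Lemma \ref{pos}.
\end{proof}

\section{Desingularization}\label{glu}

In this section $X$ is the resolution of $X_0$ from \S\ref{top}, and $m\ge1$ is fixed.

\begin{theorem}\label{des}
There are an open set $\mathcal U\subset H^2(X;\R)$ containing a nonzero class of square zero, and constants $\varepsilon_0,C>0$, with the following property. Let $L$ be a complex line bundle over $X$ such that $2\pi\varepsilon c_1(L)\in\mathcal U$ for some $0<|\varepsilon|<\varepsilon_0$. Then the sphere bundle of $L^{\oplus(m+1)}$ carries a metric $g$ with $\Ric(g)=4g$ and volume at most $C|\varepsilon|$.
\end{theorem}

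\subsection{Reduction to $X$}\label{red}

Let $g_{FS}$ be the Fubini-Study metric on $\CP^m$ with $\Ric=4g_{FS}$. Let $\varpi$ be the multiple of its K\"ahler form which represents $2\pi c_1(\mathcal O(-1))$. Given a closed $2$-form $F$ on $X$ and $\varepsilon\in\R$, there is locally a principal $\R$-bundle over $X\times\CP^m$ with a connection $\theta$ such that $d\theta=F+\varepsilon\varpi$.

Put $E=TX\oplus\R$ and $\mathcal S=\mathrm{Sym}^2E^\ast\oplus\R$. By means of $\theta$, a positive section $\gamma=(\gamma_E,f)$ of $\mathcal S$ defines the local metric $\hat\gamma=\gamma_E+fg_{FS}$. If $\varepsilon\ne0$ and $[F]=2\pi\varepsilon c_1(L)$, we can take $\theta/\varepsilon$ to be a connection on the circle bundle of $L\boxtimes\mathcal O(-1)$. This circle bundle is the sphere bundle of $L^{\oplus(m+1)}$, and $\hat\gamma$ is then a metric on it.

Suppose first that $\varepsilon=0$ and $\hat\gamma=g+e^{2\varphi}\theta^2+g_{FS}$. Write $(F\circ F)_{ij}=F_{il}F_j{}^l$. The horizontal, vertical and mixed components of the Ricci tensor on $E$ are
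\begin{equation}\label{kk}
\Ric(g)-\nabla^2\varphi-d\varphi^2-\tfrac12e^{2\varphi}F\circ F,\qquad-\Delta\varphi-|d\varphi|^2+\tfrac12e^{2\varphi}|F|^2,\qquad\pm\tfrac12e^{-2\varphi}d^\ast(e^{3\varphi}F).
\end{equation}
In general, the same formulas over $X\times\CP^m$ show that $\Ric(\hat\gamma)$ is a section of $\mathcal S$. They also show that it depends on $\varepsilon$ only through an added term, equal to $\varepsilon^2$ times a smooth pointwise function of $\gamma$.

Given a reference section $\gamma_\ast$, let $W(\gamma)\in\Gamma(E)$ be the DeTurck field of $\hat\gamma$ with respect to $\hat\gamma_\ast$, computed at $\varepsilon=0$. That is, $W$ is the $\hat\gamma$-trace of the difference of the two Levi-Civita connections. The section $L_W\hat\gamma$ of $\mathcal S$ is independent of $\varepsilon$, since $W$ has no component along $\CP^m$. Define
\[
\Phi(\gamma)=2\Ric(\hat\gamma)-8\hat\gamma-L_{W(\gamma)}\hat\gamma.
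\]
This is a quasilinear elliptic operator on $X$. For $\varepsilon=0$, its linearization at $\gamma_\ast$ is $\Delta_L-8$. If $\Phi(\gamma)=0$, the contracted Bianchi identity gives
\begin{equation}\label{bia}
\nabla^\ast\nabla W-\Ric(W)=0
\end{equation}
with respect to $\hat\gamma$.

We let $\Z_2\subset K$ act by $-1$ on the second summand of $E$, and we only use $T^2$-invariant forms $F$ whose sign is changed by $\Z_2$. Then all these operators are $K$-equivariant. From now on, all sections of $E$ and $\mathcal S$ are $K$-invariant.

\subsection{Gibbons-Hawking spaces}

Let $p$ be a singular point of $X_0$ with local group $\Gamma$. We give $N=N_p$ its complex orientation, and denote its exceptional spheres by $\Sigma_j$. We need the following standard facts \cite{GibHaw78}, \cite[Chapters 7 and 8]{Joy00}, \cite{Biq16}.

For any positive numbers $\alpha=(\alpha_j)$, the Gibbons-Hawking ansatz with collinear centers gives a $K$-invariant hyperk\"ahler metric $g_\alpha$ on $N$. One of its K\"ahler forms, $\omega_\alpha$, is $T^2$-invariant and has periods $\alpha_j$ on the $\Sigma_j$. The other two are rotated by $T^2$. There is an equivariant chart at infinity, with radius function $r$, in which $g_\alpha$ and $\omega_\alpha$ differ from the Euclidean metric $g_e$ and from $\omega_e$ by $O(r^{-4})$. Here and below, such estimates include the corresponding estimates for all derivatives. The data depend smoothly on $\alpha$, and the estimates are locally uniform in $\alpha$.

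Each class in $H^2(N;\R)$ has a unique $L^2$ harmonic representative. It is anti-self-dual and $O(r^{-4})$. We write $\Omega(\eta)$ for the one with periods $\eta=(\eta_j)$, and $\Omega_j$ for the one Poincar\'e dual to $\Sigma_j$. A closed form $\Theta=O(r^{-4})$ has an $O(r^{-3})$ primitive near infinity, so by Stokes' theorem
\begin{equation}\label{pd}
\int_N\Theta\wedge\Omega_j=\int_{\Sigma_j}\Theta.
\end{equation}
If $\xi$ generates the triholomorphic circle action $\mathrm{diag}(e^{\sqrt{-1}\phi},e^{-\sqrt{-1}\phi})$, then $\bar\omega_\alpha=\frac12d\xi^\flat$ is exact, anti-self-dual, and equal to $\bar\omega_e+O(r^{-4})$.

Let $I$ be the complex structure of $\omega_\alpha$. For a symmetric $2$-tensor $h$, let $h^-$ be the anti-self-dual component of the skew part of $h(I\cdot,\cdot)$. Let $o_j$ be the traceless $I$-invariant symmetric tensor with $o_j^-=\Omega_j$. Then $\langle h,o_j\rangle\,dv=-2h^-\wedge\Omega_j$.

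\begin{lemma}\label{ker}
The $o_j$ form a basis of the space of $K$-invariant symmetric tensors $h=O(r^{-1})$ on $N$ with $\Delta_Lh=0$.
\end{lemma}

\begin{proof}
The trace of $h$ vanishes by the maximum principle. Traceless tensors are sections of $\Lambda^+\otimes\Lambda^-$, and $\Lambda^+$ has a parallel frame. In this frame $h$ is a triple of anti-self-dual forms, and $\Delta_L$ acts on each of them as $\Delta_H$. A decaying solution of $\Delta_H\Omega=0$ is $O(r^{-2})$, so integration by parts shows that it is closed. A nonzero constant form times $r^{-2}$ is not closed. Hence the leading term of $\Omega$ vanishes, and $\Omega\in L^2$. The $L^2$ harmonic forms are $T^2$-invariant, so a $T^2$-invariant $h$ has a component only along $\omega_\alpha$. Conversely, $o_j$ is $K$-invariant, because $\Z_2$ changes the signs of both $\omega_\alpha$ and $\Omega_j$.
\end{proof}

For prescribed periods $\eta$, we use on $N$ the closed and coclosed form
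\[
F_{\alpha,\eta}=A_p\,\omega_\alpha+F^-,\qquad F^-=B_p\,\bar\omega_\alpha+\Omega(\eta-A_p\alpha).
\]
It has periods $\eta$, and it equals $F_0(p)+O(r^{-4})$.

\subsection{Approximate solutions}

From now on $j$ runs over the exceptional spheres of all the singular points, $G_p=e^{2\varphi_0(p)}$, and $p$ denotes the point to which $\Sigma_j$ belongs. By Lemma \ref{coe}, we can fix a closed ball $\mathcal B$ of vectors $\eta$ for which all the numbers
\begin{equation}\label{al}
\alpha_j^0(\eta)=-G_pA_p\eta_j/\kappa_p
\end{equation}
are positive. Fix also a compact box $\mathcal A$ of positive vectors $\alpha$ which contains $\alpha^0(\mathcal B)$ in its interior. Our parameters are a small $t>0$ and
\begin{equation}\label{ran}
\alpha\in\mathcal A,\qquad\eta\in\mathcal B,\qquad\delta\in H^2(X_0;\R)\text{ with }|\delta|\le t^3,\qquad|\varepsilon|\le t^2.
\end{equation}
All estimates below are uniform in the range \eqref{ran}.

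Take normal coordinates for $g_0$ on a ball $r\le r_0$ around $p$. The data are even, because the torus contains $-1$. So
\[
g_0=g_e+H,\qquad\varphi_0=\varphi_0(p)+\varphi',\qquad F_0=F_0(p)+d\nu_0,
\]
where $H=H_2+O(r^4)$ and $\varphi'=\varphi_2+O(r^4)$ have quadratic leading terms, and $\nu_0=O(r^3)$. Identify the end of $N_p$ with this chart by the dilation of ratio $t$. For a fixed large $R$ and $r\ge Rt$, we then have
\[
t^2g_\alpha=g_e+h_t,\qquad t^2F_{\alpha,\eta}=F_0(p)+d\nu_t,\qquad h_t=O(t^4r^{-4}),\qquad\nu_t=O(t^4r^{-3}).
\]
Let $\chi$ be a radial cutoff on $N_p$ which is $0$ for $r\le R$ and $1$ for $r\ge2R$, and let $\chi_t$ be its dilate. Let $\chi_0$ be a radial cutoff which is $1$ for $r\le r_0/2$ and $0$ for $r\ge r_0$. On $Rt\le r\le r_0$, put
\[
g_t=g_e+\chi_tH+\chi_0h_t,\qquad\varphi_t=\varphi_0(p)+\chi_t\varphi',\qquad F_t=F_0(p)+d(\chi_t\nu_0+\chi_0\nu_t).
\]
Extend these data inwards by $(t^2g_\alpha,\varphi_0(p),t^2F_{\alpha,\eta})$, and outwards by $(g_0,\varphi_0,F_0+F_\delta)$. Here $F_\delta$ is a closed form in the class $\delta$, depending linearly on $\delta$, which has the same symmetry as $F_0$ and vanishes on the balls $r\le r_0$. In the splitting of Lemma \ref{form},
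\begin{equation}\label{cla}
[F_t]=[F_0]+\delta+t^2\eta.
\end{equation}
This follows by pairing $F_t$ with the $\Sigma_j$ and with closed forms vanishing on the balls. Notice that the class does not depend on $\alpha$.

We apply \S\ref{red} with $F=F_t$ and the reference section $\gamma_t$ given by $g_t+e^{2\varphi_t}\theta^2+g_{FS}$. Let $\rho$ be a weight function on $X$ which is comparable to $t$ on $r\le Rt$, to $r$ on $Rt\le r\le r_0$, and to $1$ elsewhere. For a section $h$, let $\|h\|_2$ be the supremum over $z\in X$ of $\rho(z)$ times the $C^{2,1/2}$ norm of $h$ on a ball of radius comparable to $\rho(z)$ around $z$. In this local norm, derivatives are scaled by the corresponding powers of $\rho(z)$. Define $\|h\|_0$ in the same way, using $\rho^3$ and $C^{0,1/2}$.

\begin{lemma}\label{err}
$\Phi(\gamma_t)=O(t^4\rho^{-4})$ on $r\le r_0$, and $\Phi(\gamma_t)=O(t^3)$ elsewhere. In particular, $\|\Phi(\gamma_t)\|_0\le Ct^3$.
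\end{lemma}

\begin{proof}
The gauge term vanishes, and the term containing $\varepsilon$ is $O(t^4)$. We estimate the expressions \eqref{kk}. The metric $t^2g_\alpha$ is Ricci-flat, and $F_{\alpha,\eta}$ is coclosed. So the error is bounded on $r\le2Rt$.

On $2Rt\le r\le r_0/2$ we use, in addition, that $(g_0,\varphi_0,F_0)$ is an exact solution. The remaining terms are of two kinds. Those of the first kind are $O(|h_t|+|d\nu_t|)$. Those of the second kind contain one of $H,\varphi',d\nu_0=O(r^2)$, one of $h_t,d\nu_t=O(t^4r^{-4})$, and at most two derivatives in total. Both kinds are $O(t^4r^{-4})$.

For $r\ge r_0/2$, the data differ from the exact solution by $F_\delta$ and by terms of order $t^4$.
\end{proof}

\subsection{The obstruction}

Regard $o_j^t=\chi_0t^2o_j$ as a section of $\mathcal S$. It is $O(t^4\rho^{-4})$. Integrals over $X$ are taken with respect to $g_t$.

\begin{proposition}\label{obs}
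As $t\to0$,
\[
t^{-4}\int_X\langle\Phi(\gamma_t),o_j^t\rangle\longrightarrow4(\kappa_p\alpha_j+G_pA_p\eta_j).
\]
\end{proposition}

\begin{proof}
We drop the subscript $p$. On compact subsets of $N$ we have $t^{-2}g_t=g_\alpha+t^2\chi H_2+O(t^4)$. By \eqref{kk}, the horizontal component of $\frac12t^{-2}\Phi(\gamma_t)$ converges there to
\[
\mathcal E=\Ric'_{g_\alpha}(\chi H_2)-\nabla^2(\chi\varphi_2)-\tfrac12G\,F_{\alpha,\eta}\circ F_{\alpha,\eta}-4g_\alpha,
\]
where $\Ric'$ is the linearized Ricci tensor. By Lemma \ref{err}, $\mathcal E=O(r^{-4})$, and by dominated convergence the limit in question is
\begin{equation}\label{lim}
2\int_N\langle\mathcal E,o_j\rangle=-4\int_N\mathcal E^-\wedge\Omega_j.
\end{equation}
We will write $\mathcal E^-$ as the anti-self-dual part of a closed form.

For the first term we argue as in \cite{Biq13}. Let $\omega_1,\omega_2,\omega_3$ be an orthogonal frame of $\Lambda^+$, with $|\omega_i|^2=2$, for some metric with curvature operator $\mathcal R$. The connection forms $a_i$ of $\Lambda^+$ can be normalized so that $\mathcal R(\omega_1)=da_1\pm a_2\wedge a_3$. The anti-self-dual part of $\mathcal R(\omega_1)$ is $\Ric^-$, formed with the almost complex structure of $\omega_1$. Apply this to the metrics $g_\alpha+\epsilon\chi H_2$, with frames depending smoothly on $\epsilon$ and starting at the parallel frame with $\omega_1=\omega_\alpha$. At $\epsilon=0$ all the $a_i$ vanish. So the $\epsilon$-derivative of $\mathcal R(\omega_1)$ is an exact form $\vartheta$, whose anti-self-dual part is $\Ric'_{g_\alpha}(\chi H_2)^-$. The linearized curvature of $g_e+\epsilon H_2$ is the constant tensor $\mathcal R_0$, the curvature of $g_0$ at $p$. Hence $\vartheta=\mathcal R_0(\omega_e)+O(r^{-4})$.

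Next, $(\nabla^2f)^-$ is the anti-self-dual part of $\sqrt{-1}\,\partial\bar\partial f$. Finally, $\omega_\alpha\circ\omega_\alpha$ and $F^-\circ F^-$ are multiples of $g_\alpha$, and the cross term gives $(\frac12F_{\alpha,\eta}\circ F_{\alpha,\eta})^-=AF^-$. So $\mathcal E^-$ is the anti-self-dual part of the closed form
\[
\Theta=\vartheta-\sqrt{-1}\,\partial\bar\partial(\chi\varphi_2)-GA\,F^-.
\]
At infinity, $\Theta$ is a torus-invariant constant form plus $O(r^{-4})$. This constant form is self-dual, since $\mathcal E$ decays. It is therefore $\Lambda\omega_e$, where
\[
\Lambda=\tfrac12\langle\mathcal R_0\omega_e,\omega_e\rangle-\tfrac14\Delta_{g_0}\varphi_0(p).
\]
Since $\omega_\alpha\wedge\Omega_j=0$, we can apply \eqref{pd} to $\Theta-\Lambda\omega_\alpha$. This gives
\begin{equation}\label{per}
\int_N\mathcal E^-\wedge\Omega_j=\int_{\Sigma_j}(\Theta-\Lambda\omega_\alpha)=-GA(\eta_j-A\alpha_j)-\Lambda\alpha_j.
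\end{equation}

It remains to compute $\Lambda$. The only nonzero components of $F_0(p)$ are $F_{12}=A+B$ and $F_{34}=A-B$. By O'Neill's formula \cite[9.28]{Bes87}, the four planes spanned by one of $e_1,e_2$ and one of $e_3,e_4$ have curvature $K_{12}$ for $g_0$, and
\[
\langle\mathcal R_0e^{12},e^{34}\rangle=R(e_1,e_2,e_3,e_4)+\tfrac12G(A^2-B^2).
\]
Hence, by \eqref{kap},
\[
\tfrac12\langle\mathcal R_0\omega_e,\omega_e\rangle=\tfrac14\scal(g_0)-2K_{12}+\langle\mathcal R_0e^{12},e^{34}\rangle=\tfrac14\scal(g_0)+\kappa-4+\tfrac12G(A^2-B^2).
\]
On the other hand, the trace of the horizontal Einstein equation \eqref{kk} at $p$ reads
\[
\scal(g_0)-\Delta_{g_0}\varphi_0=16+2G(A^2+B^2).
\]
Thus $\Lambda=\kappa+GA^2$. The proposition follows from \eqref{lim} and \eqref{per}.
\end{proof}

\subsection{Linear estimates}

Let $P_t=\Delta_L-8$ act on $\mathcal S$, and let $Q_t=\nabla^\ast\nabla-\Ric$ act on $E$. Both are formed with $\hat\gamma_t$ at $\varepsilon=0$. The form $F_t$ is bounded, and $d\varphi_t=O(\rho)$. So these operators have the following limits as $t\to0$.
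\begin{enumerate}
\item On compact subsets of the regular part of $X_0$, they converge to the corresponding operators of $Y\times\CP^m$. These are $(\Delta_L-8)\oplus(-\Delta-8)$ and $\Delta_H-8$ on $Y$.
\item On compact subsets of $N_p$, the operators $t^2P_t$ and $t^2Q_t$ converge to direct sums of operators of $g_\alpha$. These are $\Delta_L$ on symmetric tensors (for $P_t$ only), and $\nabla^\ast\nabla$ on $1$-forms and functions.
\item At scales $t\ll r\ll1$, the rescaled operators converge to the componentwise Euclidean Laplacian on $(\C^2\setminus0)/\Gamma$.
\end{enumerate}
Put $\tilde o_j=(1-\chi_t)t^2o_j$, so that $\|\tilde o_j\|_0\le Ct^3$. The matrix $\int_N(1-\chi)\langle o_i,o_j\rangle$ is positive definite, because the $\Omega_j$ have independent periods. Let $\mathcal V$ be the space of $K$-invariant $C^{2,1/2}$ sections of $\mathcal S$ which are $L^2$-orthogonal to all the $\tilde o_j$.

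\begin{lemma}\label{lin}
For small $t$, we have
\[
\|h\|_2+t^3|c|\le C\Bigl\|P_th-\sum c_j\tilde o_j\Bigr\|_0,\qquad\|W\|_2\le C\|Q_tW\|_0
\]
for all $h\in\mathcal V$, all real vectors $c=(c_j)$, and all $K$-invariant $W$. The map $(h,c)\mapsto P_th-\sum c_j\tilde o_j$ is an isomorphism onto the $K$-invariant $C^{0,1/2}$ sections.
\end{lemma}

\begin{proof}
Suppose that the first estimate fails. Then there is a sequence with $t\to0$ along which its left-hand side equals $1$ and the norm on the right tends to $0$. We pass to subsequences freely.

On $N_p$, the sections $th$ converge locally to some $h_\infty=O(r^{-1})$, and $t^3c\to c^\infty$. By (2) and the maximum principle, $h_\infty$ is a symmetric tensor on $N_p$. It satisfies $\Delta_Lh_\infty=\sum c_j^\infty(1-\chi)o_j$. Integration against $o_i=O(r^{-4})$ gives $c^\infty=0$. Lemma \ref{ker} and the orthogonality condition then give $h_\infty=0$.

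On the regular part of $X_0$, the sections $h$ converge locally to an element of the kernel in (1), which is $O(r^{-1})$ at the singular points. In dimension $4$ such singularities are removable. So the limit vanishes by Proposition \ref{nd}.

By the Schauder estimates, $\sup\rho|h|$ does not tend to $0$. It must therefore be attained at points with $t\ll r\ll1$. Rescaling at these points, we get from (3) a nonzero harmonic function on $\C^2\setminus0$ bounded by $Cr^{-1}$. No such function exists. This proves the first estimate. The second is proved in the same way, and in that case there is no kernel on $N_p$.

Finally, $P_t$ differs from $\nabla^\ast\nabla+1$ by equivariant terms of lower order. So it has index zero on $K$-invariant sections, and the same is true of the map in the statement.
\end{proof}

\subsection{Proof of Theorem \ref{des}}

Write $\Phi(\gamma_t+h)=\Phi(\gamma_t)+P_th+\mathcal N(h)$. We have $|h|\le Ct^{-1}\|h\|_2$. As long as $t^{-1}\|h\|_2$ and $t^{-1}\|h'\|_2$ are small, it follows that
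\[
\|\mathcal N(h)-\mathcal N(h')\|_0\le C\bigl(t^{-1}\|h\|_2+t^{-1}\|h'\|_2+\varepsilon^2\bigr)\|h-h'\|_2.
\]
By Lemmas \ref{err} and \ref{lin} and the contraction mapping principle, there are $h\in\mathcal V$ and $c$, depending continuously on $\alpha$, such that
\begin{equation}\label{sol}
\Phi(\gamma_t+h)=\sum c_j\tilde o_j,\qquad\|h\|_2\le Ct^3.
\end{equation}

Put $b_j=t^{-4}\int_X\langle\Phi(\gamma_t+h),o_j^t\rangle$. Then $c=0$ iff all $b_j=0$. Let us check that $h$ does not affect the limit of $b_j$. We have $|h|\le Ct^3\rho^{-1}$ and $|\mathcal N(h)|\le Ct^6\rho^{-4}$, so
\[
\int_X\langle\mathcal N(h),o_j^t\rangle=O(t^6).
\]
On $r\le r_0$, the formal adjoint $P_t^\ast$ differs from the operator (2) of the metric $t^2g_\alpha$ by terms of the form $O(\rho^2)\nabla^2+O(1)\nabla+O(\rho^{-1})$. Since $\Delta_Lo_j=0$, we get $|P_t^\ast o_j^t|\le Ct^4\rho^{-5}$. Hence
\[
\int_X\langle P_th,o_j^t\rangle=\int_X\langle h,P_t^\ast o_j^t\rangle=O(t^5).
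\]
By Proposition \ref{obs} and \eqref{al}, $b_j\to4\kappa_p(\alpha_j-\alpha_j^0(\eta))$ uniformly in the range \eqref{ran}. So for small $t$, and for all $\eta,\delta,\varepsilon$ in that range, the map $\alpha\mapsto(b_j)$ has degree one at the origin on $\mathcal A$. In particular it has a zero.

At such a zero, $\gamma=\gamma_t+h$ solves $\Phi(\gamma)=0$, and it is smooth by elliptic regularity. The operator in \eqref{bia} differs from $Q_t$ by $O(t^2)$, as an operator from $\|\cdot\|_2$ to $\|\cdot\|_0$. By Lemma \ref{lin}, $W(\gamma)=0$. Thus $\Ric(\hat\gamma)=4\hat\gamma$.

Let $\mathcal U$ be the set of classes \eqref{cla} with $\eta$ in the interior of $\mathcal B$ and $|\delta|<t^3$. It is open, and it does not contain $0$. By Lemma \ref{iso}, the square of such a class is
\[
2[F_0]\cdot\delta+\delta^2+t^4\eta^2.
\]
Since $[F_0]\ne0$, this takes both signs as $\delta$ varies, provided that $t$ is small. So $\mathcal U$ contains a class of square zero.

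Fix such a $t$, and let $\varepsilon_0=t^2$. If $2\pi\varepsilon c_1(L)\in\mathcal U$, then by \S\ref{red} our solution is an Einstein metric on the sphere bundle of $L^{\oplus(m+1)}$. The circle fibers over $X\times\CP^m$ have length $O(|\varepsilon|)$, and the volume of the base is bounded. This completes the proof. \qed

\section{Positive Einstein manifolds}\label{pe}

We now choose the line bundles. Recall that an odd indefinite unimodular form is diagonalizable over $\Z$, and so is determined by $b^+$ and $b^-$ \cite{MilHus73}.

\begin{lemma}\label{lat}
Let $H$ be an odd indefinite unimodular lattice of rank at least $3$, let $e\in H$ be a nonzero vector with $e^2=0$, and let $d\in\Z$. There are vectors $z_j\in H$ with $z_j^2=d$, and real numbers $\lambda_j$ with $|\lambda_j|\to\infty$, such that $z_j/\lambda_j\to e$.
\end{lemma}

\begin{proof}
Every odd integer is a difference of two squares. Using a third diagonal coordinate when $d$ is even, we find $z\in H$ with $z^2=d$. If $z\cdot e=0$, take $z_j=z+je$. Otherwise, choose $f\in H$ orthogonal to $e$ with $f^2\ne0$. This is possible because $e^\perp/\R e$ is nondegenerate and nonzero. Then
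\[
z_j=z+2j(z\cdot e)f-\bigl(2j(z\cdot f)+2j^2f^2(z\cdot e)\bigr)e
\]
has square $d$, and we take $\lambda_j=-2j^2f^2(z\cdot e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After reversing the orientation if necessary, we may assume that $a=b^+<b=b^-$. By Lemma \ref{form} and Wall's theorem \cite{Wal64}, $X$ is $h$-cobordant to the manifold constructed in \S\ref{top}. The given bundle extends over the $h$-cobordism. Its total space is a simply connected $h$-cobordism of dimension at least $8$, and hence a product by Smale's theorem. (This device was used for Einstein metrics in \cite{CatLeB97, LeBLi26}.) So we may assume that $X$ is the manifold of \S\ref{top}.

The quadric of isotropic lines in $H^2(X;\R)$ is nonsingular and has a rational point. By projection from that point, its rational points are dense. Hence there are an integral class $e\ne0$ with $e^2=0$, and a number $\varepsilon_\ast\ne0$, such that $2\pi\varepsilon_\ast e\in\mathcal U$. Suppose that $L_j$ are line bundles with $c_1(L_j)/\lambda_j\to e$ and $|\lambda_j|\to\infty$. For large $j$, Theorem \ref{des} applies to $L_j$ with $\varepsilon=\varepsilon_\ast/\lambda_j$. It gives Einstein metrics on the sphere bundles of $L_j^{\oplus(m+1)}$, with volumes tending to zero. It remains to choose the $L_j$ so that these bundles are diffeomorphic to $M$.

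Let $m=1$. The sphere bundle of $L\oplus L$ is that of $L\oplus\bar L$, which is the principal $SU(2)$-bundle with $c_2=-c_1(L)^2$. Principal $SU(2)$-bundles over $X$ are classified by $c_2$. So Lemma \ref{lat} provides suitable $L_j$ for each of them, including the trivial one.

Let $m\ge2$, and take $c_1(L_j)=2je$. The real vector bundle $L_j^{\oplus(m+1)}$ is spin, has rank at least $6$, and has $p_1=(m+1)c_1(L_j)^2=0$. Spin bundles of rank at least $5$ over $X$ are classified by $\frac12p_1\in H^4(X;\Z)\cong\Z$. So this bundle is trivial, and its sphere bundle is $X\times S^{2m+1}$.

Finally, the scalar curvature of unit volume Einstein metrics is locally constant on the moduli space \cite[12.52]{Bes87}. After rescaling to unit volume, our metrics have positive scalar curvatures tending to zero. So they lie in infinitely many components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prod}]
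By Theorem \ref{main}, only two cases remain. If the signature is zero, then $X$ has the intersection form of a connected sum of copies of $S^2\times S^2$, or of copies of $\CP^2\sharp\overline{\CP}{}^2$. These manifolds have positive Einstein metrics by \cite[Theorem 1.2]{LiSun26}. Otherwise, up to orientation, $X$ has the intersection form of $\CP^2\sharp j\overline{\CP}{}^2$ with $j\in\{2,3,4\}$. These have positive Einstein metrics by \cite{CheLeBWeb08, TiaYau87}. In both cases, the $h$-cobordism argument above shows that $X\times S^{2m+1}$ is diffeomorphic to the product of a positive Einstein $4$-manifold with a sphere. Giving the sphere the same Einstein constant completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bes87}
A.~L. Besse, \emph{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{Biq13}
O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013), 197--252.

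\bibitem{Biq16}
O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. II}, Invent. Math. \textbf{204} (2016), 473--504.

\bibitem{BiqOzu23}
O.~Biquard and T.~Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, preprint, 2023.

\bibitem{BroLaf26}
K.~Broder and R.~A. Lafuente, \emph{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.

\bibitem{CatLeB97}
F.~Catanese and C.~LeBrun, \emph{On the scalar curvature of Einstein manifolds}, Math. Res. Lett. \textbf{4} (1997), 843--854.

\bibitem{Che11}
D.~Chen, \emph{Examples of Einstein manifolds in odd dimensions}, Ann. Global Anal. Geom. \textbf{40} (2011), 339--377.

\bibitem{CheLuPop06}
W.~Chen, H.~L\"u, and C.~N. Pope, \emph{General Kerr-NUT-AdS metrics in all dimensions}, Classical Quantum Gravity \textbf{23} (2006), 5323--5340.

\bibitem{CheLeBWeb08}
X.~Chen, C.~LeBrun, and B.~Weber, \emph{On conformally K\"ahler, Einstein manifolds}, J. Amer. Math. Soc. \textbf{21} (2008), 1137--1168.

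\bibitem{ChuSte26}
A.~C.-P. Chu and D.~Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{CveLuPagPop09}
M.~Cveti\v{c}, H.~L\"u, D.~N. Page, and C.~N. Pope, \emph{New Einstein-Sasaki and Einstein spaces from Kerr-de Sitter}, J. High Energy Phys. (2009), no.~7, 082.

\bibitem{GibHaw78}
G.~W. Gibbons and S.~W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem{HamHouOotYas07}
N.~Hamamoto, T.~Houri, T.~Oota, and Y.~Yasui, \emph{Kerr-NUT-de Sitter curvature in all dimensions}, J. Phys. A \textbf{40} (2007), F177--F184.

\bibitem{HasSakYas05}
Y.~Hashimoto, M.~Sakaguchi, and Y.~Yasui, \emph{New infinite series of Einstein metrics on sphere bundles from AdS black holes}, Comm. Math. Phys. \textbf{257} (2005), 273--285.

\bibitem{Hit74}
N.~Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. \textbf{9} (1974), 435--441.

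\bibitem{Joy00}
D.~D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, Oxford, 2000.

\bibitem{LeBLi26}
C.~LeBrun and M.~Li, \emph{Einstein constants and smooth topology, revisited}, arXiv:2611.24817.

\bibitem{LiSun26}
M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{Maz82}
P.~O. Mazur, \emph{Proof of uniqueness of the Kerr-Newman black hole solution}, J. Phys. A \textbf{15} (1982), 3173--3180.

\bibitem{MilHus73}
J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Springer-Verlag, New York, 1973.

\bibitem{OrlRay70}
P.~Orlik and F.~Raymond, \emph{Actions of the torus on $4$-manifolds. I}, Trans. Amer. Math. Soc. \textbf{152} (1970), 531--559.

\bibitem{Ozu22}
T.~Ozuch, \emph{Noncollapsed degeneration of Einstein $4$-manifolds, II}, Geom. Topol. \textbf{26} (2022), 1529--1634.

\bibitem{Ozu26}
T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

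\bibitem{TiaYau87}
G.~Tian and S.-T. Yau, \emph{K\"ahler-Einstein metrics on complex surfaces with $C_1>0$}, Comm. Math. Phys. \textbf{112} (1987), 175--203.

\bibitem{Wal64}
C.~T.~C. Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. \textbf{39} (1964), 141--149.

\bibitem{WanZil90}
M.~Y. Wang and W.~Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. \textbf{31} (1990), 215--248.

\end{thebibliography}

\end{document}
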